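\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\calclayout

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\rarrow}{\longrightarrow}
\newcommand{\ot}{\otimes}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\KM}{K^{\mathrm M}}
\newcommand{\et}{\text{\rm\'et}}

\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\gr}{gr}

\theoremstyle{plain}
\newtheorem*{thm}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\newtheorem*{lem1}{Lemma 1}
\newtheorem*{lem2}{Lemma 2}

\begin{document}

\title[The algebra of logarithmic forms is Koszul]
{The algebra of logarithmic forms\\ over a separably closed field is Koszul}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
 We prove that the Milnor ring modulo~$p$ of a separably closed or
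pseudo algebraically closed field of characteristic~$p$ is Koszul, and
deduce Positselski's Koszulity conjecture for henselian discretely
valued fields of mixed characteristic with such residue fields.
 Over a separably closed field of characteristic~$p$, a modulo~$p$
version of Goncharov's polylogarithmic complex is shown to be
a resolution of the Milnor K-group in all weights less than~$p$.
\end{abstract}

\maketitle

\section*{Introduction}

 The subject of this paper is the algebra~$\nu$ of logarithmic
differential forms of a field $F$ of prime characteristic~$p$, that is,
the $\Z/p$-algebra generated by the forms $dx/x$ with $x\in F^*$.
 By the theorem of Bloch, Kato, and Gabber~\cite{BK}, it is the Milnor
ring $\KM(F)/p$; by that of Geisser and Levine~\cite{GL}, it is
the whole of the motivic cohomology of $F$ with coefficients~$\Z/p$.
 It also enters the description of the Galois cohomology of discretely
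valued fields of characteristic zero with the residue field~$F$.

 The $K(\pi,1)$-conjecture predicts that motivic cohomology is computed
by the Ext groups in the category of mixed Tate motives.
 Positselski~\cite{Partin} showed that, for the coefficients $\Z/p$ in
characteristic~$p$, this is equivalent to Koszulity of~$\nu$.
 The question is a companion of his \emph{Koszulity Conjecture}, going
back to~\cite{PV}: the algebra $\KM(K)/p$ should be Koszul for every
field $K$ containing a primitive $p$-th root of unity.
 The stronger \emph{Module Koszulity Conjecture~1}
of~\cite{Pbogom,Pnum} says that $\KM_+(K)/p$ is a Koszul module over
the exterior algebra of $K^*/K^{*p}$, provided that $p$ is odd or
$\sqrt{-1}\in K$.

 Both conjectures were proven in~\cite{Pnum} for one-dimensional local
and global fields.
 The first one is also known when the maximal pro-$p$ Galois group is
of elementary type~\cite{MPQT}; see~\cite{MPPT,Feu} for related work.
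 In characteristic~$p$, the only case we have found in the literature
is $[F:F^p]\le p$, when $\nu$ vanishes above degree
one~\cite[Subsection~2.0]{Pnum}.

 We solve the problem in characteristic~$p$ locally in the \'etale
topology.
 Namely, both Koszulity and module Koszulity of~$\nu$ are established
for all separably closed fields, with no restriction on $[F:F^p]$.
 The proof also covers fields without cyclic extensions of degree~$p$ and
pseudo algebraically closed fields.
 It follows that the \'etale motivic cohomology modulo~$p$ of
an \emph{arbitrary} field of characteristic~$p$ is given by the Ext
groups of an explicit abelian category.
 In characteristic zero, we obtain the two conjectures above for
henselian discretely valued fields with any of these residue fields.
 This includes the inertia group of every discrete valuation with
residue characteristic~$p$ on a field containing a primitive $p$-th
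root of unity.
 For imperfect residue fields these Galois groups are infinitely
generated, and their cohomological dimension can be arbitrarily large.

 Module Koszulity is the counterpart of Goncharov's freeness conjecture
(see \cite{Gon2} and the introduction to~\cite{Pbogom}).
 Goncharov further predicts that the classical polylogarithms supply all
the generators, so that his polylogarithmic complexes~\cite{Gon1}
compute motivic cohomology.
 With rational coefficients this has been studied mostly in low weights
and for number fields~\cite{Gon1,GR,KRS1,KRS2}.
 We prove the modulo~$p$ form of this prediction over separably closed
fields of characteristic~$p$ in all weights $n<p$, and show that for
imperfect fields it fails in some weight $n\le p+3$.

 The key idea is borrowed from Positselski's paper~\cite{Pdisk}.
 If a DG-algebra and its cohomology are Koszul modules over an exterior
algebra, then so is the positive part of the algebra of cocycles;
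and such module Koszulity implies Koszulity of the algebra itself.
 In~\cite{Pdisk} the hypothesis on the cohomology comes from
the Poincar\'e lemma.
 Here it comes from the Cartier isomorphism, and one has to pass from
closed forms to logarithmic ones by solving Artin--Schreier equations.
 This last step is the reason for our assumptions on~$F$.
 We do not prove Koszulity of $\KM(F)/p$ for arbitrary fields, and we
make no claims about rational coefficients.

\section{Regularity over Exterior Algebras}  \label{regularity}

 Throughout the paper $k=\Z/p$, unadorned tensor products are taken
over~$k$, and all gradings on algebras and modules are nonnegative.
 No finiteness conditions are imposed.
 Following~\cite{PV,Pbogom}, we call a graded algebra $A$ with $A_0=k$
\emph{Koszul} if the spaces $\Tor^A_{ij}(k,k)$ are zero for $i\ne j$.
 A graded module $M$ over such an algebra is \emph{Koszul} if the same
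holds for $\Tor^A_{ij}(k,M)$.

 Let $V$ be a vector space, $\Lambda(V)$ its exterior algebra, and
$\Gamma(V)$ its algebra of divided powers.
 A linear function $\lambda$ on $V$ defines the derivation
$\partial_\lambda$ of $\Gamma(V)$ taking $v^{[i]}$ to
$\lambda(v)v^{[i-1]}$.
 For a graded $\Lambda(V)$-module $M$, consider the complex $K(V,M)$
with the terms $K^q=\Gamma(V)\ot M_q$ and the differential
$$
 \partial\colon\Gamma^i(V)\ot M_q\rarrow\Gamma^{i-1}(V)\ot M_{q+1},
 \qquad \partial(\gamma\ot m)=
 \textstyle\sum_\alpha\partial_{\lambda_\alpha}\gamma\ot v_\alpha m.
$$
 Here $v_\alpha$ is a basis of $V$ and $\lambda_\alpha$ are
the coordinate functions.
 Denote by $H^q_i(V,M)$ the cohomology at $\Gamma^i(V)\ot M_q$, and
put $H^q(V,M)=\bigoplus_iH^q_i(V,M)$.
 The complex $K(V,\Lambda(V))$ is the standard free resolution of~$k$,
so
$$
 H^q_i(V,M)=\Tor^{\Lambda(V)}_{i,\,i+q}(k,M).
$$
 The connecting maps of a short exact sequence of modules raise $q$
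and lower~$i$ by one.
 We write $M(1)$ for the module with $M(1)_q=M_{q-1}$ and the sign of
the action of $V$ changed; then $H^q_i(V,M(1))=H^{q-1}_i(V,M)$.

 Let us say that $M$ has \emph{regularity at most}~$r$ if
$H^q(V,M)=0$ for all $q>r$.
 Regularity at most~$0$ means that $M$ is Koszul.
 Regularity at most~$1$ means that $M_+$ is Koszul in the grading
shifted by one~\cite[Lemma in Section~1]{Pdisk}.
 We will use the following criterion of Positselski
(see \cite[Theorem~6.1]{Pbogom} or~\cite[Sections~1 and~3]{Pdisk}):
\emph{if $\Lambda(V)\to A$ is a homomorphism of graded algebras,
$A_0=k$, and the $\Lambda(V)$-module $A$ has regularity at most~$1$,
then the algebra $A$ is Koszul.}

\begin{lem1}
 Let $W\subset V$ be a subspace and $M$ a graded $\Lambda(V)$-module.
 If $H^q(W,M)=0$, then $H^q(V,M)=0$.
\end{lem1}

\begin{proof}
 Write $V=W'\oplus W$, so that $\Gamma(V)=\Gamma(W')\ot\Gamma(W)$, and
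filter $K(V,M)$ by the degree in $\Gamma(W')$.
 The filtration is finite in each internal degree, and its quotients are
the complexes $\Gamma^j(W')\ot K(W,M)$.
\end{proof}

 The next lemma is the theorem of~\cite[Section~1]{Pdisk} in the form
needed here.
 We include a short proof.

\begin{lem2}
 Let $\Omega$ be a graded $\Lambda(V)$-module with a differential~$d$
of degree~$1$ anticommuting with the action of~$V$.
 Put $Z=\ker d$ and $B=d\Omega$.
 If $\Omega$ and $Z/B$ are Koszul modules, then $Z$ and $B$ have
regularity at most~$1$.
\end{lem2}

\begin{proof}
 Fix $q\ge2$.
 The exact sequence $0\to Z(1)\to\Omega(1)\to B\to0$ gives an injection
of $H^q_i(V,B)$ into $H^q_{i-1}(V,Z)$.
 The exact sequence $0\to B\to Z\to Z/B\to0$ gives a surjection of
$H^q_i(V,B)$ onto $H^q_i(V,Z)$.
 Since $H^q_{-1}=0$, all these spaces vanish by induction on~$i$.
\end{proof}

\section{Module Koszulity for Logarithmic Forms}  \label{logarithmic}

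 Let $F$ be a field of characteristic~$p$.
 Put $V=F^*/F^{*p}$ and denote by $\ell(x)\in V$ the class of
$x\in F^*$.
 The group law of $V$ is written additively; note that $\ell(-1)=0$.
 Let $\Omega$ be the de~Rham algebra of $F$ over~$k$, and let
$B\subset Z\subset\Omega$ be the exact and the closed forms.
 The rule $\ell(x)\mapsto dx/x$ embeds $V$ into $\Omega^1$ and makes
$\Omega$, $Z$, and $B$ modules over $\Lambda(V)$.

 The Cartier operator is a surjective homomorphism of graded rings
$C\colon Z\to\Omega$ with the kernel~$B$, such that $C(a^p)=a$ and
$C(dx/x)=dx/x$.
 In particular, it is $\Lambda(V)$-linear.
 Define the modules $\nu$ and $Q$ by the exact sequence
$$
 0\rarrow\nu\rarrow Z\xrightarrow{\;1-C\;}\Omega\rarrow Q\rarrow0.
$$
 The Bloch--Kato--Gabber theorem~\cite[Theorem~2.1]{BK} identifies
the algebra $\nu$ with $\KM(F)/p$; thus $\nu^1=V$.
 The space $Q^q$ is Kato's group $H^{q+1}_p(F)$.
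 The module $Q$ is generated by $Q^0=F/\wp F$, where $\wp(a)=a^p-a$.

 If $W\subset V$ is spanned by the classes of a $p$-basis of~$F$, then
$\Omega=\Lambda(W)\ot F$ is a free $\Lambda(W)$-module.
 Hence $\Omega$ and $Z/B\simeq\Omega$ are Koszul $\Lambda(V)$-modules by
Lemma~1 from Section~\ref{regularity}.
 Applying Lemma~2 from the same section, we get, for every field~$F$,
\begin{equation}  \label{vanishing}
 H^q(V,\Omega)=0 \ \text{ for $q\ge1$}, \qquad
 H^q(V,Z)=H^q(V,B)=0 \ \text{ for $q\ge2$}.
\end{equation}

 The space $H^0(V,\Omega)$ is also easy to describe.
 Let $\delta\colon V\ot F\to\Omega^1$ be the map
$\ell(x)\ot a\mapsto a\,dx/x$, and put $N=\ker\delta$.
 On the divided power algebra $\Gamma(V)\ot F=\Gamma_F(V\ot F)$,
the differential $\partial$ is the derivation taking $\xi^{[i]}$ to
$\xi^{[i-1]}\ot\delta(\xi)$.
 For any subspace $U\subset V$ we have
\begin{equation}  \label{cycles}
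 \ker\bigl(\partial|_{\Gamma(U)\ot F}\bigr)
 =\Gamma_F\bigl(N\cap(U\ot F)\bigr).
\end{equation}
 Indeed, let $N'$ be a complement to $N\cap(U\ot F)$ in $U\ot F$.
 Then $\delta$ is injective on~$N'$, so $\partial$ is injective on
the part of $\Gamma_F(N')$ of positive degree.

 Our assumption on the field will be the following one.

\smallskip
\begin{itemize}
\item[$(*)$] For any $w_1$,~\dots, $w_s\in F$ linearly independent
over~$k$ and any $a_1$,~\dots, $a_s\in F$, there exists $c\in F$ such
that $cw_j-a_j\in\wp F$ for all~$j$.
\end{itemize}
\smallskip

\noindent
 Recall that $F$ is \emph{pseudo algebraically closed} if every
geometrically integral variety over $F$ has a rational point.

\begin{lem1}
 The condition $(*)$ holds if $F=\wp F$ (in particular, if $F$ is
separably closed), if $F$ is pseudo algebraically closed, or if $F$
is perfect.
\end{lem1}

\begin{proof}
 The first case is trivial.
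 In general, we need a rational point on the curve $X$ defined by
the equations $z_j^p-z_j=cw_j-a_j$, \ $1\le j\le s$.
 Every nontrivial $k$-linear combination of the right-hand sides has
a simple pole at $c=\infty$, so it does not lie in
$\wp(\overline F(c))$.
 By Artin--Schreier theory, $X$ is a geometrically connected \'etale
covering of the line.
 This settles the second case.
 The curve $X$ is a torsor under the smooth connected unipotent group
obtained by putting $a_j=0$, and such torsors over a perfect field are
trivial~\cite[III.2.1]{Ser}.
\end{proof}

\begin{lem2}
 If $F$ satisfies $(*)$, then the map
$H^0(V,\Omega)\to\Gamma(V)\ot Q^0$ is surjective, and $Q^q=0$ for
$q\ge1$.
\end{lem2}

\begin{proof}
 If $F$ is perfect, then $V=0$ and there is nothing to prove.
 So we may assume that $F$ is infinite.
 It suffices to lift an element $\gamma\ot(a\bmod\wp F)$, where
$\gamma=\ell(x_1)^{[\alpha_1]}\dotsm\ell(x_r)^{[\alpha_r]}$ with all
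$\alpha_j\ge1$.

 Choose $t_j\in F^*$ so that the monomials $y^\beta$,
\ $0\le\beta_j\le\alpha_j$, in the elements $y_j=t_j^px_j$ are linearly
independent over~$k$.
 This is possible, since one only has to avoid the zeros of finitely
many nonzero polynomials in $t_1$,~\dots,~$t_r$.
 In particular, $1+y_j\ne0$.
 The elements
$$
 \xi_j=\ell(x_j)\ot y_j-\ell(1+y_j)\ot(1+y_j)
$$
belong to $N$, because $\delta(\xi_j)=dy_j-d(1+y_j)$.
 We have
$$
 \xi_1^{[\alpha_1]}\dotsm\xi_r^{[\alpha_r]}=
 \sum_{0\le\beta\le\alpha}\gamma_\beta\ot w_\beta, \qquad
 w_\beta=\prod_jy_j^{\beta_j}(-1-y_j)^{\alpha_j-\beta_j},
$$
where $\gamma_\beta\in\Gamma(V)$ and $\gamma_\alpha=\gamma$.
 The $w_\beta$ form another basis of the span of the~$y^\beta$.
 By~$(*)$, there is $c\in F$ with $cw_\alpha\equiv a$ and
$cw_\beta\equiv0$ modulo $\wp F$ for all $\beta\ne\alpha$.
 Then $c\,\xi_1^{[\alpha_1]}\dotsm\xi_r^{[\alpha_r]}$ is a cycle
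by~\eqref{cycles}, and it is the required lifting.

 It follows that the differential $V\ot Q^0\to Q^1$ of the complex
$K(V,Q)$ is zero.
 As $Q$ is generated by $Q^0$, this proves the second assertion.
\end{proof}

\begin{thm}
 Let $F$ be a field of characteristic~$p$ satisfying~$(*)$.
 Then the $\Lambda(V)$-module $\nu$ has regularity at most~$1$.
 In other words, $\KM_+(F)/p$ is a Koszul module over the exterior
algebra of $F^*/F^{*p}$ in the grading shifted by one.
\end{thm}

\begin{proof}
 Put $I=(1-C)Z$.
 For $q\ge1$, the sequence $0\to I\to\Omega\to Q\to0$
and~\eqref{vanishing} identify $H^q(V,I)$ with the cokernel of the map
$$
 H^{q-1}(V,\Omega)\rarrow H^{q-1}(V,Q).
$$
 By Lemma~2, the target is zero for $q\ge2$, and the map is surjective
for $q=1$.
 So $H^q(V,I)=0$ for all $q\ge1$.
 Now the sequence $0\to\nu\to Z\to I\to0$ gives exact sequences
$$
 H^{q-1}(V,I)\rarrow H^q(V,\nu)\rarrow H^q(V,Z),
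$$
whose outer terms vanish for $q\ge2$.
\end{proof}

\begin{cor}
 The algebra $\KM(F)/p$ is Koszul for every field $F$ of
characteristic~$p$ which is separably closed, or has no cyclic
extensions of degree~$p$, or is pseudo algebraically closed.
\end{cor}

\begin{proof}
 Combine Lemma~1, Theorem, and the criterion from
Section~\ref{regularity}.
\end{proof}

 For an arbitrary field, the same two exact sequences give isomorphisms
$H^q(V,\nu)\simeq H^{q-2}(V,Q)$ for $q\ge3$.
 So what prevents the argument from going further is the structure of
Kato's cohomology as a module over $\Lambda(V)$.

\section{Remarks on Tate Motives}  \label{motives}

 By~\cite{GL}, the motivic cohomology group $H^i(F,\Z/p(n))$ of a field
of characteristic~$p$ is $\nu^n$ for $i=n$ and zero otherwise.
 In this situation, \cite[Theorem in Subsection~1.2]{Partin} says that
the Ext groups in the abelian category of mixed Tate motives agree with
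the morphisms in the triangulated category if and only if $\nu$ is
Koszul.
 Thus the $K(\pi,1)$-conjecture with coefficients $\Z/p$ holds over
all fields satisfying~$(*)$.

 For such fields the algebras $\KM(F)/p^r$ are Koszul over $\Z/p^r$ as
well.
 Indeed, $\KM(F)$ has no $p$-torsion~\cite{Izh}.
 So the bar-complex of $\KM(F)/p^r$ consists of free $\Z/p^r$-modules
and has a filtration with $r$ quotients, each isomorphic to
the bar-complex of $\KM(F)/p$.

\medskip
 Now let $F$ be any field of characteristic~$p$, with a separable
closure $F^s$ and the absolute Galois group~$G$.
 Put $A=\KM(F^s)/p$.
 According to~\cite{GL}, the \'etale motivic cohomology of $F$ is
$$
 H^i_\et(F,\Z/p(n))=H^{i-n}(G,A_n).
$$
 Let $D$ be the coalgebra quadratic dual to~$A$.
 Its component $D_n\subset A_1^{\ot n}$ consists of the tensors killed
by the multiplication of any two adjacent factors.
 Denote by $\M_F$ the abelian category of $\Z$-graded $D$-comodules with
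a compatible discrete action of~$G$, and by $k(n)\in\M_F$ the trivial
comodule placed in the degree~$-n$.

\begin{prop}
 For every field $F$ of characteristic~$p$ and all $i$, $n\ge0$, there
is an isomorphism
$\Ext^i_{\M_F}(k(0),k(n))\simeq H^i_\et(F,\Z/p(n))$.
\end{prop}

\begin{proof}
 The algebra $A$ is Koszul by Corollary from Section~\ref{logarithmic}.
 Hence the Koszul complex is a $G$-equivariant right resolution of
$k(n)$ by the comodules $D\ot A_j$, \ $j\ge0$, where $A_j$ is placed in
the degree $j-n$ \cite[Subsection~3.3]{Pbogom}.
 The functor $D\ot{-}$ is exact and right adjoint to the exact forgetful
functor from $\M_F$ to graded discrete $G$-modules.
 Therefore $\Ext^*_{\M_F}(k(0),\,D\ot A_j)$ is $H^*(G,A_n)$ for $j=n$
and zero for $j\ne n$.
\end{proof}

\section{Polylogarithmic Complexes}  \label{polylogarithms}

 We keep the notation of Section~\ref{logarithmic}.
 Let $P$ be the $k$-vector space with the basis $[x]$, where
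$x\in F\setminus\{0,1\}$.
 For $n\ge2$, define inductively the spaces $\B_n=P/\ker\delta_n$ and
the classes $\{x\}_n\in\B_n$ of the elements $[x]$ by the rules
$$
 \delta_2[x]=\ell(x)\wedge\ell(1-x)\in\Lambda^2(V), \qquad
 \delta_n[x]=\{x\}_{n-1}\ot\ell(x)\in\B_{n-1}\ot V.
$$
 The maps $\delta_m$ extend to the differentials of the complex
\begin{equation}  \label{goncharov}
 \B_n\rarrow\B_{n-1}\ot V\rarrow\dotsb\rarrow\B_2\ot\Lambda^{n-2}(V)
 \rarrow\Lambda^n(V),
\end{equation}
placed in the degrees from $1$ to~$n$.

 This is Goncharov's construction~\cite{Gon1} with the coefficients
$\Z/p$, except for one point.
 He factors out only those elements of $\ker\delta_n$ that come from
functional equations, since the remaining ones should account for
the first motivic cohomology group.
 As $H^1(F,\Z/p(n))=0$ for $n\ge2$, we factor out the whole kernel.
 So exactness of~\eqref{goncharov} at the first term holds by definition,
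and the question concerns the other terms.

 We begin with an additive statement, valid for any field of
characteristic~$p$.
 The presentation of $\Omega^1$ used in its proof is classical; it
underlies Cathelineau's infinitesimal polylogarithms~\cite{Cat}.
 Denote by $\Phi$ the endomorphism $\gamma\ot a\mapsto\gamma\ot a^p$ of
$\Gamma(V)\ot F$.
 We let $d$ and $C$ act on the second tensor factor.
 For any $z\in\Gamma(V)\ot F$, the element $\partial\Phi z$ is closed,
and
\begin{equation}  \label{frobenius}
 C\partial\Phi z=\partial z.
\end{equation}

\begin{lem}
 Let $0\le n<p$, and let $c\in\Gamma^n(V)\ot F$ be an element such that
$\partial c\in\Gamma^{n-1}(V)\ot B^1$.
 Then $c$ is a finite sum of elements of the form $\ell(y)^{[n]}\ot y$
with $y\in F^*$.
\end{lem}

\begin{proof}
 For $n=0$ this is obvious.
 Let $n\ge1$, and consider first the case $\partial c=0$.
 Then $c\in\Gamma^n_F(N)$ by~\eqref{cycles}.

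 The $F$-vector space $N$ is spanned by the elements
$\sum_s\ell(u_s)\ot u_s$, where $u_s\in F^*$ and $\sum_su_s=0$.
 Indeed, these elements lie in~$N$.
 Modulo their span, $u\mapsto\ell(u)\ot u$ is a derivation of~$F$, and
it induces a map inverse to~$\delta$.

 Since $n<p$, the element $c$ is a sum of products
$a\xi_1\dotsm\xi_n$, where $a\in F^*$ and
$\xi_j=\sum_s\ell(u_{js})\ot u_{js}$ with $\sum_su_{js}=0$.
 For every choice of indices $\sigma=(s_1,\dots,s_n)$, put
$y_\sigma=au_{1s_1}\dotsm u_{ns_n}$.
 Expanding the divided power of a sum, we obtain
$$
 \sum_\sigma\ell(y_\sigma)^{[n]}\ot y_\sigma=
 \sum_{m_0+\dotsb+m_n=n}\bigl(\ell(a)^{[m_0]}\ot a\bigr)
 \prod_{j=1}^n\Bigl(\sum_s\ell(u_{js})^{[m_j]}\ot u_{js}\Bigr).
$$
 The $j$-th factor of the product vanishes if $m_j=0$.
 So the only surviving term has $m_0=0$ and $m_1=\dotsb=m_n=1$, and it
equals $a\xi_1\dotsm\xi_n$.
 This proves the assertion when $\partial c=0$.

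 In the general case we use induction on~$n$.
 Write $\partial c=dc'$ with $c'\in\Gamma^{n-1}(V)\ot F$.
 Then $d\partial c'=-\partial dc'=0$, so $\partial c'$ is closed and
$C\partial c'$ is a cycle in $K^1(V,\Omega)$.
 By~\eqref{vanishing}, we have $C\partial c'=\partial z$ for some
$z\in\Gamma^{n-1}(V)\ot F$.
 Replacing $c'$ with $c'-\Phi z$ does not change $dc'$, and
by~\eqref{frobenius} it makes $\partial c'$ exact.
 The induction hypothesis then gives $c'=\sum_j\ell(y_j)^{[n-1]}\ot y_j$.
 Since
$$
 \partial\bigl(\ell(y)^{[n]}\ot y\bigr)=\ell(y)^{[n-1]}\ot dy,
$$
the difference $c-\sum_j\ell(y_j)^{[n]}\ot y_j$ is killed
by~$\partial$, and the first case applies.
\end{proof}

\begin{thm}
 Let $F$ be a field of characteristic~$p$ with $F=\wp F$, for example
a separably closed one.
 Then, for $2\le n<p$, the complex~\eqref{goncharov} has no cohomology
in the degrees less than~$n$, and its cohomology in the degree~$n$ is
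$\KM_n(F)/p$.
\end{thm}

\begin{proof}
 Let $J$ be the kernel of the surjection $\Lambda(V)\to\nu$.
 It vanishes in the degrees $0$ and~$1$, and has regularity at most~$2$
by Theorem from Section~\ref{logarithmic}.
 So $J$ is a Koszul module in the grading shifted by two.
 For $m\ge2$, put
$$
 T_m=H^2_{m-2}(V,J)\subset\Gamma^{m-2}(V)\ot J_2.
$$
 The Koszul resolution of $J$ \cite[Proposition~4]{Pbogom} provides
exact sequences
\begin{equation}  \label{resolution}
 0\rarrow T_n\rarrow T_{n-1}\ot V\rarrow\dotsb\rarrow
 T_2\ot\Lambda^{n-2}(V)\rarrow\Lambda^n(V)\rarrow\nu^n\rarrow0.
\end{equation}
 The differentials are induced by the injective maps
$T_m\to T_{m-1}\ot V$ coming from the comultiplication in $\Gamma(V)$.

 The element $s_m(x)=\ell(x)^{[m-2]}\ot\ell(x)\wedge\ell(1-x)$ belongs
to $T_m$, and for $m\ge3$ its image in $T_{m-1}\ot V$ is
$s_{m-1}(x)\ot\ell(x)$.
 By induction on~$m$, the rule $\{x\}_m\mapsto s_m(x)$ is therefore
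an embedding $\B_m\to T_m$.
 These embeddings make~\eqref{goncharov} a subcomplex
of~\eqref{resolution}.
 It remains to show that the elements $s_n(x)$ span $T_n$ whenever
$2\le n<p$.

 Let $\tau\in T_n$.
 By exactness of $K(V,\Lambda(V))$, we have $\tau=\partial\alpha$ with
$\alpha\in\Gamma^{n-1}(V)\ot V$.
 Since $\tau$ has coefficients in $J_2$, the element $\alpha$ is a cycle
when viewed in $K^1(V,\Omega)$.
 By~\eqref{vanishing}, $\alpha=\partial z$ for some
$z\in\Gamma^n(V)\ot F$.
 Put $c=z-\Phi z$.
 Then $\partial c$ is closed, and $C\partial c=C\alpha-\alpha=0$
by~\eqref{frobenius}.
 So Lemma applies, and $c=\sum_j\ell(y_j)^{[n]}\ot y_j$.

 Choose $z_j\in F$ with $z_j-z_j^p=y_j$.
 The element $\gamma=z-\sum_j\ell(y_j)^{[n]}\ot z_j$ is fixed by~$\Phi$,
so it belongs to $\Gamma^n(V)$.
 Thus
$$
 \alpha=\partial\gamma+\sum_j\ell(y_j)^{[n-1]}\ot z_j\,dy_j/y_j.
$$
 From $y_j=-\prod_{e\in k}(z_j-e)$ we get
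$$
 z_j\,\frac{dy_j}{y_j}=\sum_{e\in k}\frac{z_j\,dz_j}{z_j-e}
 =p\,dz_j+\sum_{e\in k}\frac{e\,dz_j}{z_j-e}
 =\sum_{e\in k}e\,\frac{d(z_j-e)}{z_j-e}.
$$
 Put $x_{je}=-y_j/(z_j-e)^p$.
 Then $1-x_{je}=(z_j-e)^{1-p}$, so $\ell(x_{je})=\ell(y_j)$ and
$\ell(1-x_{je})=\ell(z_j-e)$.
 Hence the equality
$$
 \alpha=\partial\gamma+\sum_{j,e}e\,\ell(x_{je})^{[n-1]}\ot\ell(1-x_{je})
$$
holds in $\Gamma^{n-1}(V)\ot V$.
 Applying the differential of $K(V,\Lambda(V))$, we conclude that
$\tau=\sum_{j,e}e\,s_n(x_{je})$.
\end{proof}

\begin{cor}
 Let $F$ be any field of characteristic~$p$, and let $2\le n<p$.
 Then the Galois hypercohomology of $F$ with coefficients in
the complex~\eqref{goncharov} of the field $F^s$ is isomorphic to
$H^*_\et(F,\Z/p(n))$.
\end{cor}

\begin{proof}
 By Theorem, this complex of discrete Galois modules is quasi-isomorphic
to $\KM_n(F^s)/p$ placed in the degree~$n$.
\end{proof}

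 The bound on the weight is close to the best possible.

\begin{prop}
 If $F=\wp F$ and $F$ is imperfect, then the conclusion of Theorem fails
for some $n$ with $p\le n\le p+3$.
\end{prop}

\begin{proof}
 Suppose that it holds for all $n\le p+3$.
 Comparing \eqref{goncharov} with~\eqref{resolution} and using induction
on~$n$, we see that $T_{p+3}$ is spanned by the elements $s_{p+3}(x)$.

 Choose $y\in F\setminus F^p$.
 The classes $\ell(y)$ and $\ell(1+y)$ are linearly independent.
 Let $U$ be their span, and let $\lambda$, $\mu$ be linear functions on
$V$ restricting to the dual basis of~$U^*$.
 The space $N\cap(U\ot F)$ is spanned by
$\xi=\ell(y)\ot y-\ell(1+y)\ot(1+y)$.
 The operator
$\theta=\partial_\lambda^p\partial_\mu-\partial_\lambda\partial_\mu^p$
commutes with $\partial$ and~$\Phi$.
 It kills the divided powers of every element of~$V$, hence it kills
$T_{p+3}$.
 On the other hand, $\theta\xi^{[p+3]}=(y-y^p)\,\xi^{[2]}$.

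 Choose $z\in\Gamma^{p+3}(U)\ot F$ with $z-\Phi z=\xi^{[p+3]}$.
 Then $\alpha=\partial z=\partial\Phi z$ is closed and fixed by~$C$, so
$\alpha\in\Gamma^{p+2}(U)\ot V$.
 Its differential in $K(V,\Lambda(V))$ belongs to $T_{p+3}$.
 Therefore $\theta\alpha\in U\ot V$ has zero image in $\Lambda^2(V)$,
which means that $\theta\alpha=\partial\gamma$ with
$\gamma\in\Gamma^2(U)$.
 By~\eqref{cycles}, $\theta z-\gamma=b\,\xi^{[2]}$ for some $b\in F$.
 Applying $1-\Phi$, we get
$$
 (y-y^p)\,\xi^{[2]}=b\,\xi^{[2]}-b^p(\Phi\xi)^{[2]}.
$$
 The vectors $\xi$ and $\Phi\xi$ are not proportional, so $b=0$ and
$y=y^p$, a contradiction.
\end{proof}

\section{Module Koszulity for Valued Fields}  \label{valued}

 Let $K$ be a henselian discretely valued field of characteristic zero
containing a primitive $p$-th root of unity~$\zeta$.
 Suppose that its residue field $F$ has characteristic~$p$, and keep
the notation of Section~\ref{logarithmic} for~$F$.
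 Let $\pi$ be a uniformizer and $e'$ the valuation of $(\zeta-1)^p$.
 The algebra $A=\KM(K)/p$ is isomorphic to $H^*(G_K,\Z/p)$
\cite[Theorem~5.12]{BK}.

 Put $U^0=A$.
 For $m\ge1$, let $U^m\subset A$ be the ideal generated by the classes
of the units congruent to~$1$ modulo~$\pi^m$.
 One has $U^mU^{m'}\subset U^{m+m'}$ \cite[Lemma~4.1]{BK}.
 The quotients $\gr^m=U^m/U^{m+1}$ were computed by Kato and by Bloch
and Kato (see \cite{Kato}, \cite[Section~5]{BK}, or
the exposition~\cite{Nak}).
 In the degree~$q$, they are
$$
 \gr^m_q\simeq
 \begin{cases}
  \nu^q\oplus\nu^{q-1} & \text{for $m=0$},\\
  \Omega^{q-1} & \text{for $0<m<e'$, \ $p\nmid m$},\\
  \Omega^{q-1}/Z^{q-1}\oplus\Omega^{q-2}/Z^{q-2}
     & \text{for $0<m<e'$, \ $p\mid m$},\\
  Q^{q-1}\oplus Q^{q-2} & \text{for $m=e'$},
 \end{cases}
$$
and $U^m=0$ for $m>e'$.

 These isomorphisms are given by symbols, as follows; tildes denote
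liftings to units of~$K$, and $\tilde0=0$.
 For $m=0$, a symbol in $F$ is sent to the symbol of the liftings.
 For $m\ge1$, the form $a\,dx_1/x_1\wedge\dotsb\wedge dx_r/x_r$ is sent
to $\{1+\pi^m\tilde a,\tilde x_1,\dots,\tilde x_r\}$, with $\pi^m$
replaced by $(\zeta-1)^p$ when $m=e'$.
 On the second summand, one multiplies the resulting symbol
by~$\{\pi\}$.

\begin{thm}
 Suppose that the residue field $F$ satisfies~$(*)$.
 Then the algebra $A$ is Koszul.
 If $p$ is odd or $\sqrt{-1}\in K$, then $A_+$ is a Koszul module over
$\Lambda(K^*/K^{*p})$ in the grading shifted by one.
\end{thm}

\begin{proof}
 Put $\widetilde V=\gr^0_1=V\oplus k\pi$.
 We have $\{x,x\}=\{x,-1\}$ for $x\in K^*$, and the class of $-1$ lies
in~$U^1$.
 So there is a homomorphism of graded algebras
$\Lambda(\widetilde V)\to\gr A$.
 Let us check that every $\gr^m$ has regularity at most~$1$
over $\Lambda(\widetilde V)$.

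 If $p\nmid m$, then $\gr^m\simeq\Omega(1)$ as a $\Lambda(V)$-module, and
it suffices to use~\eqref{vanishing} and Lemma~1 from
Section~\ref{regularity}.
 In the other cases, the formulas above show that
$\gr^m\simeq M\ot\Lambda(k\pi)$ as a $\Lambda(\widetilde V)$-module.
 Here $M$ is $\nu$, or $(\Omega/Z)(1)\simeq B$, or $Q(1)$.
 Since the cohomology of $K(k\pi,\Lambda(k\pi))$ is~$k$, the K\"unneth
formula gives
$$
 H^q(\widetilde V,\,M\ot\Lambda(k\pi))\simeq H^q(V,M).
$$
 For $q\ge2$ this is zero in all three cases.
 For $\nu$ this is Theorem from Section~\ref{logarithmic}, and for $B$
it is~\eqref{vanishing}.
 The module $Q(1)$ is concentrated in the degree~$1$ by Lemma~2 from
Section~\ref{logarithmic}.

 By the criterion from Section~\ref{regularity}, the algebra $\gr A$ is
Koszul.
 In each internal degree, the bar-complex of $A$ has a finite filtration
whose associated graded complex is the bar-complex of $\gr A$.
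 Hence $A$ is Koszul.

 If $p$ is odd or $\sqrt{-1}\in K$, then $A$ is a quotient algebra of
$\Lambda(A_1)$.
 Choose a subspace $W\subset A_1$ projecting isomorphically
onto~$\widetilde V$.
 The ideals $U^m$ form a finite filtration of $A$ by
$\Lambda(W)$-submodules with the quotients $\gr^m$.
 So $A$ has regularity at most~$1$ over $\Lambda(W)$, and therefore over
$\Lambda(A_1)$, by Lemma~1 from Section~\ref{regularity}.
\end{proof}

\begin{cor}
 Let $L$ be a field of characteristic zero containing a primitive
$p$-th root of unity, and let $I\subset G_L$ be the inertia group of
a discrete valuation of $L$ with residue characteristic~$p$.
 Then the algebra $H^*(I,\Z/p)$ is Koszul.
\end{cor}

\begin{proof}
 The group $I$ is the absolute Galois group of the strict henselization
of~$L$.
 This is a henselian discretely valued field with a separably closed
residue field, so Theorem applies.
\end{proof}

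\end{document}
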